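\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Power-Saving Uniformity in Short Intervals]{Power-Saving Gowers Uniformity for the M\"obius Function in Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

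\begin{abstract}
We prove that for every $k\ge 2$ and $\varepsilon>0$ there is $c>0$ such that
$$\|\mu\|_{U^k(I)}\ll X^{-c},\qquad \|\Lambda-\Lambda_{\le Q}\|_{U^k(I)}\ll Q^{-c}\quad (2\le Q\le X^c)$$
for every interval $I\subseteq[1,X]$ of length at least $X^{11/19+\varepsilon}$. Here $\Lambda_{\le Q}$ is the truncated Ramanujan expansion of $\Lambda$. It follows that every linear system of finite complexity has the expected number of prime solutions in such intervals, with a power-saving error term. Earlier work gave quasi-polynomial decay for lengths $X^{5/8+\varepsilon}$ and qualitative decay for lengths $X^{3/5+\varepsilon}$. We use the recently proved zero-free half-plane for Dirichlet $L$-functions and the large value estimate of Guth and Maynard. We use neither nilsequences nor an inverse theorem for the Gowers norms.
\end{abstract}

\maketitle

\section{Introduction}
The Gowers uniformity of the M\"obius and von Mangoldt functions was established by Green, Tao and Ziegler \cite{GT1,GT2,GTZ} in order to count prime solutions of linear systems. It has since been strengthened in two respects.
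\begin{itemize}
\item[1.] \emph{The rate of decay.} Tao and Ter\"av\"ainen \cite{TT} obtained doubly logarithmic bounds. Leng \cite{L1} obtained the first quasi-polynomial bound beyond $U^2$, namely for the $U^3$ norm.
\item[2.] \emph{The length of the interval.} Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT} proved uniformity on $(X,X+H]$ for $H\ge X^{5/8+\varepsilon}$.
\end{itemize}
The strongest results in the literature are the following. In them $\mu_{Siegel}$ and $\Lambda_{Siegel}$ are the models of \cite{TT}, and $\Lambda_{Cr}$ is the Cram\'er model, all with sifting level $\exp(\log^{1/10}X)$.

\begin{theorem}\label{known}
Let $k\ge2$, $\varepsilon>0$ and $H\le X$.
\begin{itemize}
\item[1.] \textup{(\cite{L1} for $k=3$; \cite{L2,LSS} in general)} The $U^k([X])$ norms of $\mu-\mu_{Siegel}$ and $\Lambda-\Lambda_{Siegel}$ are $\ll\exp(-\log^cX)$.
\item[2.] \textup{(\cite{Te})} If $H\ge X^{5/8+\varepsilon}$, then $\|\Lambda-\Lambda_{Siegel}\|_{U^k(X,X+H]}\ll\exp(-\log^cX)$.
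\item[3.] \textup{(\cite{MSTT,MPPTW})} If $H\ge X^{3/5+\varepsilon}$, then the $U^k(X,X+H]$ norms of $\mu$ and $\Lambda-\Lambda_{Cr}$ are $o(1)$.
\item[4.] \textup{(\cite{PW})} If $H\ge X^{0.58+\varepsilon}$, then $\sup_\alpha|\sum_{X<n\le X+H}\mu(n)e(\alpha n)|\ll H(\log X)^{-1/3+\varepsilon}$.
\end{itemize}
\end{theorem}

A recent preprint of OpenAI \cite{OAI} proves that no Dirichlet $L$-function vanishes in $\Re s>7/8$. This removes the Siegel corrections and gives a power saving for $\|\mu\|_{U^2([X])}$. For $k\ge3$, however, the proofs of Theorem \ref{known} pass through an inverse theorem with quasi-polynomial losses, so they do not yield a power saving even on the generalized Riemann hypothesis.

A power saving for $\Lambda$ requires a model that sees moduli up to a power of $X$. We use Heath-Brown's model \cite{HB2},
$$\Lambda_{\le Q}(n):=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(n),$$
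where $c_q$ is the Ramanujan sum. Our main result is as follows.

\begin{theorem}\label{main}
Let $k\ge2$ and $\varepsilon>0$. There is $c=c(k,\varepsilon)>0$ such that, for every interval $I\subseteq[1,X]$ with $|I|\ge X^{11/19+\varepsilon}$ and every $2\le Q\le X^c$,
$$\|\mu\|_{U^k(I)}\ll_{k,\varepsilon}X^{-c},\qquad \|\Lambda-\Lambda_{\le Q}\|_{U^k(I)}\ll_{k,\varepsilon}Q^{-c}.$$
\end{theorem}

The case $k=3$, $I=[X]$ is the power-saving form of the main theorem of \cite{L1}. Since $11/19=0.5789\ldots$, the range of $|I|$ is also wider than in every part of Theorem \ref{known}, including the part on linear phases.

\begin{remark}
Theorem \ref{main} depends on \cite{OAI} only through \eqref{qrh} and \eqref{qrh2}, and any fixed zero-free half-plane would serve. Some such input is necessary, since $\|\mu\|_{U^k([X])}\ll X^{-c}$ implies that $\zeta(s)\ne0$ for $\Re s>1-c$.
\end{remark}

\subsection{General Strategy and Relation to Previous Work}
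A function with large Gowers norm correlates with its own dual function $F$, and we work with $F$ directly. The basic tool is a sampling lemma (Lemma \ref{sampling}): an average of products of dual functions hardly changes when the variables are restricted to multiples of a typical small prime $p$.

Suppose a type II sum $\sum\alpha(v)\beta(b)F(vb)$ is large. Inserting the condition $p\mid v$ shows that, on many short intervals, $\beta(b)$ correlates with $G(pb)$ for one dual function $G$ and many $p$. The main step (Theorem \ref{lifting}) deduces from this, with polynomial losses, that $\beta$ resembles $b^{iT}$ on a residue class. Lowering the degree on the given intervals is impossible, because $b^{iT}$ can have large $U^k$ norm and small $U^{k-1}$ norm there. Instead we glue the functions $G(n/p)$ into a dual function at a larger scale, and repeat until the intervals are almost as long as their distance from the origin. At that scale the degree can be lowered by shortening the intervals. An induction on $k$ then carries the conclusion back down.

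The barrier $3/5$ comes from products of four variables of size $X^{1/4}$ and of five variables of size $X^{1/5}$; see \cite{MPPTW,PW}. We treat the first by summing along polynomial curves. We write the second as $\sum\alpha(u)\beta(v)\gamma(w)F(uvw)$ and bound it by a weighted count of $8$-cycles. The sampling lemma moves a small prime from $u$ to $v$ without changing this count. After boundedly many moves, $v$ lies in the type II range.

Several ideas are borrowed.
\begin{itemize}
\item Passing to larger scales is due to Walsh \cite{W}, in the setting of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT}; see also \cite{MRTTZ}. Those papers attach a frequency or a nilsequence to each interval.
\item Degree lowering is due to Peluse \cite{Pe} and Peluse--Prendiville \cite{PP}. The additive structure of the frequencies of derivatives goes back to Gowers \cite{Go}; see also \cite{Ma}.
\item Our dual functions are those of the cut norm, as in \cite{Z}. The sampling lemma is related to the Tur\'an--Kubilius inequality and to concatenation \cite{TZ}. We prove it by Bergelson's PET induction \cite{Be}, in the weighted form of \cite{FHK}.
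\item Our decomposition is a variant of Heath-Brown's \cite{HB1}, and the tilings of Section 5 extend the type $I_2$ argument of \cite{MSTT}.
\item Pliego and Wang \cite{PW} isolated a type III case for linear phases and treated it by a different method. Traces of powers are used for a related purpose in \cite{GM}.
\end{itemize}

\subsection{Remark on the Exponent}
The natural goal is the exponent $17/30$, for which Guth and Maynard \cite{GM} prove the prime number theorem in short intervals. We do not reach it. The exponent $11/19$ is forced by the count of $8$-cycles in Lemma \ref{cycles}. The constant $c$ is very small, and we do not compute it.

\subsection{Organization of the Paper}
Section 2 fixes notation and Section 3 treats dual functions. Section 4 reduces Theorem \ref{main} to sums of three types, which are estimated in Sections 5, 6 and 7. Sections 6 and 7 rely on Theorem \ref{lifting}, which is proved in Section 8. Section 9 treats linear equations in primes. Appendix A states the results that we quote.

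\section{Notation}
We write $e(x)=e^{2\pi ix}$ and $[N]=\{1,\dots,N\}$. The symbol $\E$ denotes an average, $\|x\|$ is the distance to the nearest integer, and $\cC$ is complex conjugation. An interval is identified with the set of integers in it. Put $\Delta_hg(x)=g(x)\overline{g(x+h)}$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_k}$ for a tuple $h$. Then
$$\|g\|_{U^k(I)}^{2^k}:=\frac{\sum_{x\in\Z,\,h\in\Z^k}\Delta_h(g1_I)(x)}{\sum_{x\in\Z,\,h\in\Z^k}\Delta_h1_I(x)},$$
and the denominator is $\asymp|I|^{k+1}$.

If $|b_i|\le1$ and $b_i$ does not depend on $t_i$, then $m$ applications of Cauchy--Schwarz give
\begin{equation}\label{box}
\Big|\E_{z,t_1,\dots,t_m}\Theta(z,t)\prod_{i\le m}b_i(z,t)\Big|^{2^m}\le\E_{z,t^0,t^1}\prod_{\omega\in\{0,1\}^m}\cC^{|\omega|}\Theta(z,t_1^{\omega_1},\dots,t_m^{\omega_m}).
\end{equation}
Suppose $m\ge2$, $g$ is supported on $I$, and each $t_i$ ranges over an interval of length $O(|I|)$. Applying \eqref{box} in a cyclic group, with the cutoffs absorbed into the $b_i$, gives
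\begin{equation}\label{box2}
\sum_{t_1,\dots,t_m}g(t_1+\dots+t_m)\prod_{i\le m}b_i(t)\ll|I|^m\|g\|_{U^m(I)}.
\end{equation}

We argue along a sequence $X\to\infty$, on which all objects may depend, and we pass to subsequences without comment. We write $A\la B$ for $|A|\le X^{o(1)}B$, and $A\approx B$ for $A\la B\la A$. The $o(1)$ is uniform over any family under discussion.

A function is \emph{bounded} if it is $\la1$. A quantity is \emph{large} if its modulus is $\ga1$, and \emph{negligible} if it is $O(X^{-c})$ for some fixed $c>0$. Thus a quantity that is not negligible is large along a subsequence. \emph{Many} elements of a set means a large proportion of them. A function is \emph{at scale} $Y$ if it is supported on integers $n\asymp Y$. We use the divisor bound freely.

We may assume $\varepsilon<1/100$. Put
$$\kappa=\frac{\varepsilon}{10},\qquad\sigma=\frac8{19}-4\kappa,\qquad\tau=\sigma+\kappa,\qquad\delta=X^{-\sigma},\qquad H=\delta X.$$
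Let $R=X^{\eta+o(1)}$, where $\eta>0$ is fixed and sufficiently small in terms of $k$ and $\kappa$. Let $\cP$ be the set of primes in $(R/2,R]$, and write $\E_p$ for the average over $\cP$. The function
$$\nu(n):=\E_p\,p1_{p\mid n}$$
is bounded for $1\le n\le X^{O(1)}$.

\section{Dual Functions}
Let $\cD_k$ be the set of $F\colon\Z\to\mathbb C$ such that the function $F(y_1+\dots+y_k)$ on $\Z^k$ is a pointwise limit of convex combinations of products $b_1\cdots b_k$, where $|b_i|\le1$ and $b_i$ does not depend on $y_i$. We call $F$ \emph{$k$-dual} if $F\in X^{o(1)}\cD_k$. A $1$-dual function is constant. For $g$ supported on an interval $I$, put
$$D_kg(x):=|I|^{-k}\sum_{h\in\Z^k}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}\cC^{|\omega|}g(x+\omega\cdot h).$$

\begin{lemma}\label{dual}
\begin{itemize}
\item[(a)] $\cD_k$ is convex and is closed under products, conjugation and integer affine substitutions. It contains $e(\phi)$ for every real polynomial $\phi$ of degree less than $k$. For $k\ge2$, the indicator of a progression of length $X^{O(1)}$ is $k$-dual.
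\item[(b)] If $F\in\cD_k$, then $\sum_{n\in I}g(n)F(n)\ll|I|\,\|g\|_{U^k(I)}$.
\item[(c)] Let $g$ be bounded and supported on $I$. Then $D_kg$ agrees on $I$ with a $k$-dual function, and $\sum gD_kg\asymp|I|\,\|g\|_{U^k(I)}^{2^k}$. For $k\ge2$,
\begin{equation}\label{unfold}
D_kg(x)=|I|^{-1}\sum_h\overline{g(x+h)}\,D_{k-1}(\Delta_hg)(x).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The closure properties follow from the definition. Every monomial of $\phi(y_1+\dots+y_k)$ omits a variable. The Fourier transform of a progression has $L^1$ norm $O(\log X)$. This proves (a). Part (b) follows from \eqref{box2}, and is trivial for $k=1$.

For (c), regard $g$ as a function on $\Z/M\Z$ with $M=10|I|$. This does not change the sum defining $D_kg(x)$ for $x\in I$. Put $x=y_1+\dots+y_k$ and $h_i=y_i'-y_i$. For fixed $y'$, each factor with $\omega_i=1$ is independent of $y_i$, which proves the first claim. The other two follow by expanding the definitions.
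\end{proof}

\begin{lemma}[Sampling lemma]\label{sampling}
Fix $k,r,d,D$. There are $K,C,c>0$ with the following property. Let $\Phi(t)=\prod_{i\le r}F_i(\phi_i(t))$, where $F_i\in\cD_k$ and $\phi_i\in\Z[t_1,\dots,t_d]$ has degree at most $D$.
\begin{itemize}
\item[(a)] For every $w$ supported on $[L]^d$,
$$|\E_{t\in[L]^d}w(t)\Phi(t)|^{2^K}\ll L^{-d(K+1)}\sum_{t,h_1,\dots,h_K\in\Z^d}\Delta_hw(t).$$
\item[(b)] Suppose $L\ge R^C$, and that for each $p\in\cP$ the function $w_p$ on $(\Z/p\Z)^d$ has mean zero and $\E|w_p|\le2$. Then
$$\E_p|\E_{t\in[L]^d}w_p(t)\Phi(t)|\ll R^{-c}.$$
\end{itemize}
\end{lemma}
\begin{proof}
In the definition of $\cD_k$, put $y_1=z-y_2-\dots-y_k$, average over $y_2,\dots,y_k\in[M]$, and let $M\to\infty$. This exhibits each $F\in\cD_k$ as a pointwise limit of convex combinations of functions
$$z\mapsto\E_{x\in(\Z/M\Z)^{k-1}}f_1(x)\prod_{i=2}^kf_i(x-ze_i),\qquad|f_i|\le1,$$
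where $e_2,\dots,e_k$ is the standard basis. So it suffices to bound
$$S=\E_{x\in\mathcal G}\Big|L^{-d}\sum_tw(t)\prod_{i\le kr}f_i(x+\pi_i(t))\Big|,$$
where $\mathcal G$ is a finite abelian group and the $\pi_i\colon\Z^d\to\mathcal G$ are polynomial maps of degree at most $D$.

Factors with $\pi_i$ constant may be dropped. Let $\pi_1$ have least degree among the rest. By Cauchy--Schwarz and a translation in $x$,
\begin{multline*}
S^2\le L^{-d}\sum_h\E_x\Big|L^{-d}\sum_t\Delta_hw(t)\\
\times\prod_if_i\big(x+\pi_i(t)-\pi_1(t)\big)\overline{f_i\big(x+\pi_i(t+h)-\pi_1(t)\big)}\Big|.
\end{multline*}
Let $n_j$ be the number of classes, modulo maps of lower degree, among the maps of degree $j$ in the family. For every $h$, the new family is at most twice as large and has a lexicographically smaller vector $(n_D,\dots,n_1)$. Hence all the maps become constant within a number $J$ of steps that depends only on $kr$ and $D$. The step is also valid for the empty family, so
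$$S^{2^J}\ll L^{-dJ}\sum_{h_1,\dots,h_J}\Big|L^{-d}\sum_t\Delta_hw(t)\Big|.$$
One more application of Cauchy--Schwarz gives (a) with $K=J+1$.

For (b), absorb unimodular constants into the $w_p$ and take $w=1_{[L]^d}\E_pw_p$. We run the same steps, but after step $j$ we replace the weight by
$$w^{(j)}_h(t)=\E_{(p_\omega)\in\cP^{\{0,1\}^j}}1_{\text{all }p_\omega\text{ distinct}}\prod_{\omega\in\{0,1\}^j}\cC^{|\omega|}(1_{[L]^d}w_{p_\omega})(t+\omega\cdot h).$$
The difference $\Delta_{h_{j+1}}w^{(j)}_h-w^{(j+1)}_{h,h_{j+1}}$ involves a proportion $O(1/|\cP|)$ of the tuples of primes. In each of these tuples every prime occurs at most twice. Two different vertices $t+\omega\cdot h$ are independent and uniform modulo $p$. By the Chinese remainder theorem, the modulus of the product for such a tuple therefore has mean $O(1)$ over $(t,h)$.

The quantities $S_j$ obtained after $j$ steps thus satisfy $S_j^2\ll S_{j+1}+1/|\cP|$. For distinct primes, $\prod_\omega\cC^{|\omega|}w_{p_\omega}(t+\omega\cdot h)$ has mean zero in $t$, and its size and period are $R^{O(1)}$. Hence $S_J\ll R^{O(1)}/L$, and (b) follows.
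\end{proof}

\begin{lemma}\label{ramanujan}
Let $\psi_1,\dots,\psi_t$ be integer affine forms on $\Z^d$ whose linear parts are nonzero, pairwise non-proportional and of size $O(1)$. Put $\vartheta=1/(8t)$. Then
$$\sum_{q_1,\dots,q_t\text{ squarefree}}\ \prod_i\frac{q_i^\vartheta}{\varphi(q_i)}\ \Big|\E_n\prod_ic_{q_i}(\psi_i(n))\Big|\ll1,$$
where $\E_n$ is the mean over a period.
\end{lemma}
\begin{proof}
The sum is an Euler product. On $\Z/p\Z$ the function $c_p/\varphi(p)$ has modulus at most $1$, mean zero and $L^1$ norm $2/p$. For large $p$, any two of the $\psi_i$ are independent and uniform modulo $p$. So the factor at $p$ is $1+O(p^{t\vartheta-2})$.
\end{proof}

Let $\alpha=\sum_{q\le R}\lambda_qc_q$, the sum being over squarefree $q$, and take $t=2^K$. If $|\lambda_q|\le Aq^\vartheta/\varphi(q)$, the lemma shows that $\Delta_{h_1,\dots,h_K}\alpha(x)$ has mean $O(A^{2^K})$ over a period. Its expansion has $R^{O(1)}$ terms, each of period $R^{O(1)}$. Hence
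\begin{equation}\label{modelnorm}
\|\alpha\|_{U^K(I)}\ll A\qquad\text{whenever }|I|\ge R^{C(K)}.
\end{equation}

We call $\alpha$ \emph{balanced} if $\lambda_q\la q^{-1}(q/R)^{1/8}$. In that case we may take $A\approx R^{-\vartheta}$. A \emph{tile} of side $L$ is a set $n_0+\mathbf A[L]^d$ with $n_0\in\Z^d$ and $\mathbf A\in GL_d(\Z)$.

\begin{lemma}\label{tile}
Let $\alpha_1,\dots,\alpha_d$ be balanced, let $\Phi$ be as in Lemma \ref{sampling}, and let $\mathcal T$ be a tile of side $L\ge R^{C}$, where $C=C(k,r,d,D)$. Then $\E_{n\in\mathcal T}\alpha_1(n_1)\cdots\alpha_d(n_d)\Phi(n)$ is negligible.
\end{lemma}
\begin{proof}
Apply Lemma \ref{sampling}(a) in the coordinates of the tile. Up to an error $R^{O(1)}/L$, the right side is a bounded multiple of the mean over a period. As $\mathbf A$ is invertible over $\Z$, that mean is the product of the corresponding means for the $\alpha_i$. Each of these is negligible.
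\end{proof}

\section{Reducing to Multilinear Estimates}
\subsection{Passing to a Dual Function}
Let $\mu_{\le R}$ and $\mu_{>R}$ be the restrictions of $\mu$ to $n\le R$ and $n>R$. Put $\Lambda^\sharp=-(\mu_{\le R}\log)*1$.

\begin{theorem}\label{dualform}
Let $f$ be $\mu$ or $\Lambda-\Lambda^\sharp$, and let $F$ be a $k$-dual function supported on $(X,X+H]$. Then $H^{-1}\sum_nf(n)F(n)$ is negligible.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{dualform}]
Take $R=X^\eta$, and suppose that $\|f\|_{U^k(I)}$ is large along some sequence of pairs $(X,I)$. By Lemma \ref{dual}(c), $fF$ has large mean on $I$ for some $k$-dual $F$. Discard the integers below $X^{1/2}$. Apart from $O(X^{1-\sigma})$ points, the rest of $I$ is a disjoint union of intervals $(X',X'+X'^{1-\sigma}]$. On one of them $fF$ has large mean. This contradicts Theorem \ref{dualform}, applied with $X'$ in place of $X$ and an exponent in $[\eta,2\eta]$ in place of $\eta$. Hence $\|f\|_{U^k(I)}\ll X^{-c}$ uniformly.

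Since $1_{d\mid n}=d^{-1}\sum_{q\mid d}c_q(n)$, the coefficient of $c_q$ in $\Lambda^\sharp$ is
$$-\frac{\mu(q)}q\sum_{m\le R/q,\ (m,q)=1}\frac{\mu(m)\log(qm)}m.$$
By \eqref{qrh2}, $\Lambda^\sharp-\Lambda_{\le R}$ is balanced, so its $U^k(I)$ norm is negligible by \eqref{modelnorm}. Finally, \eqref{modelnorm} gives $\|\Lambda_{\le R}-\Lambda_{\le Q}\|_{U^k(I)}\ll Q^{-\vartheta}$ for $Q\le R$.
\end{proof}

From now until the end of Section 7, $F$ is as in Theorem \ref{dualform}.

\subsection{Type I, Type II, and Type III Sums}
Put $E=\mu_{>R}*1$, $Z=1-\nu$ and $\varpi(n)=n1_{\cP}(n)/|\cP|$. Then $\mu=\mu_{\le R}+\mu*E$ and $1=Z+\varpi*1$. Iterating,
$$\mu_{>R}=\sum_{j\ge1}\mu_{\le R}*E^{*j},\qquad\Lambda-\Lambda^\sharp=-(\mu_{>R}\log)*\sum_{j\ge0}Z*\varpi^{*j}.$$
Only $O(1/\eta)$ values of $j$ matter, since $E$ and $\varpi$ are supported on $n>R/2$. Multiplication by $\log$ is a derivation for convolution.

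It follows that on $(X,X+H]$ the function $f$ is a sum of $\la1$ functions $\pm\alpha_1*\dots*\alpha_r$ with $r=O(1/\eta)$. Each $\alpha_i$ is one of $\mu_{\le R},\varpi,E,Z$, restricted to an interval $(N_i,2N_i]$ and possibly multiplied by $\log$. At least one factor comes from $E$. We fix one such convolution, and must show that
\begin{equation}\label{goal}
\frac1H\sum_n(\alpha_1*\dots*\alpha_r)(n)F(n)
\end{equation}
is negligible. Write $N_i=X^{x_i+o(1)}$, so that $\sum x_i=1$, and put $x_S=\sum_{i\in S}x_i$.

The function $Z=-\E_pc_p$ is balanced. For $n>1$ we have $E=-\mu_{\le R}*1$, which is balanced by \eqref{qrh2}. Therefore \emph{a factor with $x_i>\eta$ is a balanced function times a $2$-dual function}. The second function accounts for the cutoff and the logarithm.

Call $\alpha_i$ \emph{null} if it comes from $E$ or if $x_i\ge3\eta$.

\begin{lemma}\label{null}
Let $x_i>0$, $q\la1$ and $|t|\le X^{O(1)}$. For some fixed $c>0$ and every $a$,
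$$\sum_{n\equiv a\ (q)}\alpha_i(n)n^{-1-it}\la(1+|t|)^{-1}+X^{-c}.$$
If $\alpha_i$ is null, the first term may be omitted.
\end{lemma}
\begin{proof}
We use \eqref{qrh} and partial summation. This treats $\mu_{\le R}$, $\varpi$ and the function $1$ directly. For $E=\mu_{>R}*1$ we sum first over the variable carrying $\mu$, and obtain the bound $\la R^{-1/8}$. For $Z=1-\varpi*1$ we sum first over the prime.

It remains to remove the first term for $Z$ when $x_i\ge3\eta$ and $|t|\le R$. The partial sums of $Z$ along the residue class are $O(R)$, so partial summation gives the bound $\la R^2/N_i$.
\end{proof}

\begin{lemma}\label{cases}
After reordering the factors, one of the following holds.
\begin{itemize}
\item[(I)] For $j=1$ or $j=3$, we have $x_1,\dots,x_j\ge\tau/2$ and $x_1+\dots+x_j\ge(j+1)\tau/2$.
\item[(II)] Some set $S$ has $\tau\le x_S\le1-\tau$.
\item[(III)] There is a partition $[r]=S\cup S'\cup\{i\}$ with $x_S,x_{S'}<\tau$ and $1-2\tau<x_i\le\tau/2$.
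\end{itemize}
\end{lemma}
\begin{proof}
Suppose all three fail. Then every set $S$ is \emph{light} ($x_S<\tau$) or \emph{heavy} ($x_S>1-\tau$), and every singleton is light. Call $i$ \emph{big} if $x_i>\tau/2$. As (III) fails, a light set stays light when we add an index that is not big.

If there were at most two big indices, $[r]$ would be a union of two light sets, which is impossible. Any two big indices form a heavy set, so there are fewer than four. Hence there are exactly three. Their exponents sum to more than $\frac32(1-\tau)\ge2\tau$, which gives (I).
\end{proof}

\section{Controlling the Type I Sum}
Put $L_0=X^{\kappa/10}$, $L=\lfloor X^{\kappa^2/100}\rfloor$ and $\rho=\delta^{1/2}$. In Sections 5--7 all tiles have side $L$.

Let $\cB\subset\R^d$ be a bounded convex set with nonempty interior. Call $h\in\Z^d\setminus\{0\}$ \emph{narrow} for $\cB$ if $|h\cdot(x-y)|\le L_0$ for all $x,y\in\cB$. Let $n(\cB)$ be the number of narrow vectors.

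\begin{lemma}[Tiling lemma]\label{tiling}
We have $|\cB\cap\Z^d|\ll(1+n(\cB))\vol\cB$. Moreover, $\Z^d$ has a partition into tiles with the following property. For every convex $\Omega\subseteq\cB$, the tiles contained in $\Omega$ cover all but $O((n(\cB)+L/L_0)\vol\cB)$ points of $\Omega\cap\Z^d$.
\end{lemma}
\begin{proof}
We use standard facts from the geometry of numbers \cite[Chapter VIII]{Ca}. Let $\mathcal K$ be the closure of $\cB-\cB$, so that $\vol\mathcal K\asymp\vol\cB$. Let $\lambda_i$ and $\lambda_i^*$ be the successive minima of $\mathcal K$ and of its polar body $\mathcal K^*$. By Minkowski's second theorem and Mahler's relation $\lambda_i\lambda^*_{d+1-i}\asymp1$,
$$|\mathcal K\cap\Z^d|\asymp\prod_i(1+\lambda_i^{-1})\asymp\vol\mathcal K\prod_i(1+\lambda_i)\asymp\vol\mathcal K\cdot|\mathcal K^*\cap\Z^d|.$$
This proves the first claim, and also the second when $n(\cB)\ge1$.

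If $n(\cB)=0$, then $\lambda_d\ll1/L_0$, so $\Z^d$ has a basis lying in $O(1/L_0)\mathcal K$. Tile with this basis. Choose a Euclidean norm whose unit ball is comparable to $\mathcal K$. In this norm the parallelepipeds spanned by the tiles have diameter $O(L/L_0)$. Those that meet the boundary of the convex set $\Omega$ therefore have total volume $O(L/L_0)\vol\cB$.
\end{proof}

\begin{proposition}
In case \textup{(I)}, the quantity \eqref{goal} is negligible.
\end{proposition}
\begin{proof}
Put $Y=N_1\cdots N_j$, and fix the product $m\asymp X/Y$ of the other variables. It suffices to show that
$$\frac1{\delta Y}\sum_{n_1,\dots,n_j}\alpha_1(n_1)\cdots\alpha_j(n_j)F(mn_1\cdots n_j)$$
is negligible. For $i\ge2$, cut the range of $n_i$ into intervals $(n_i^0,n_i^0+\rho N_i]$. Define $n_1^0$ by $mn_1^0\cdots n_j^0=X$. Since $\rho^2=\delta$, the support of the sum is covered by $O(\rho^{1-j})$ disjoint convex sets
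$$\cB=\Big\{n:\ n_i^0<n_i\le n_i^0+\rho N_i\ \ (i\ge2),\quad\Big|\sum_{i\le j}\Big(\frac{n_i}{n_i^0}-1\Big)\Big|\le C\delta\Big\},$$
each of volume $\asymp\rho^{j-1}\delta Y$. A narrow vector satisfies
$$z:=|h_1|N_1\ll L_0/\delta,\qquad h_in_i^0=h_1n_1^0+O(L_0/\rho)\quad(i\le j).$$

As $L_0/(\rho N_i)$ is negligible, all the $h_i$ are nonzero and $|h_i|\asymp z/N_i$. So a dyadic range of $z$ contains $O(z^j/Y)$ such vectors. Each of them determines every $n_i^0$ up to a factor $1+O(L_0/(\rho z))$, and is therefore narrow for $O((L_0/(\delta z))^{j-1})$ of the sets $\cB$. Hence $\sum_\cB n(\cB)\ll(L_0/\delta)^j/Y$, and
$$\frac1{\delta Y}\sum_\cB n(\cB)\vol\cB\ll\frac{L_0^j}{\rho^{j+1}Y}\la L_0^3X^{-\kappa}.$$
By Lemma \ref{tiling}, we may restrict the sum to a disjoint union of tiles with $O(\delta Y)$ points in total. Lemma \ref{tile} applies on each tile.
\end{proof}

\section{Controlling the Type II Sum}
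Let $\beta$ be bounded and at scale $B$. Put $V=X/B$, and suppose that $B,V\ga X^\tau$. Define
$$\cS(\beta):=\frac V{H^2}\sum_{v\ge1}\Big|\sum_b\beta(b)F(vb)\Big|^2=\frac1{\delta^2B^2V}\sum_{b,b'}\beta(b)\overline{\beta(b')}\sum_vF(vb)\overline{F(vb')}.$$
Only $O(\delta B^2)$ pairs $(b,b')$ contribute, and for each of them $v$ lies in an interval of length $O(\delta V)$. By Cauchy--Schwarz, case (II) follows if $\cS(\beta)$ is negligible, where $\beta$ is the convolution of the factors in some set $S$ with $\tau\le x_S\le1-\tau$.

\subsection{The Case of a Long Factor}
\begin{proposition}
In case \textup{(II)}, if some $x_i>\tau/2$, then \eqref{goal} is negligible.
\end{proposition}
\begin{proof}
Replacing $S$ by its complement if necessary, we may assume $i\in S$. Write $\beta=\alpha_i*\alpha'$, $N=N_i$ and $M=B/N$. For $m,m'\asymp M$, consider
$$\sum_{n,n'}\alpha_i(n)\overline{\alpha_i(n')}\sum_vF(vmn)\overline{F(vm'n')}.$$
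The contributing pairs $(n,n')$ are covered by $O(L_0)$ disjoint parallelograms
$$\cB=\{n_0<n\le n_0+N/L_0,\quad|n'-nm/m'|\le C\delta N\}.$$
Their total volume, summed over $m$ and $m'$, is $O(\delta B^2)$.

A narrow vector $(h,h')$ satisfies $h'\ll L_0/(\delta N)$ and $hm'+h'm\ll L_0^2M/N$. In particular $hh'\ne0$. By the divisor bound, the number of such quadruples $(h,h',m,m')$ is
$$\la\frac{L_0M}{\delta N}\Big(1+\frac{L_0^2M}N\Big)=M^2\Big(\frac{L_0}{\delta B}+\frac{L_0^3}{\delta N^2}\Big)\la M^2L_0^3X^{-\kappa}.$$
By Lemma \ref{tiling}, we may therefore restrict $(n,n')$ to tiles contained in the parallelograms.

Parametrize such a tile by $t\in[L]^2$, and put $D=\lceil5/\kappa\rceil$. Expand $X/(mn)$ about $n_0$ to degree $D$, write the result as a polynomial in $t$, and round its coefficients to integers. The resulting $\phi\in\Z[t_1,t_2]$ satisfies
$$\frac X{mn}-\phi(t)\ll VL_0^{-D}+L^D\ll\delta V$$
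on the tile. Substitute $v=\phi(t)+v_0$. Only $O(\delta V)$ values of $v_0$ contribute. For each of them, $vmn$ and $vm'n'$ are integer polynomials in $t$ of degree at most $D+1$. So Lemma \ref{tile} shows that the average over the tile is negligible.
\end{proof}

\subsection{An Inverse Theorem}
We need four definitions. In them, and in Theorem \ref{lifting}, $\delta$ may be any quantity $X^{-s+o(1)}$ with $s>0$ fixed.
\begin{itemize}
\item The \emph{cells} of mesh $\delta$ are the intervals $(e^{j\delta},e^{(j+1)\delta}]$, $j\in\Z$. A function at scale $Y$ lives on $O(1/\delta)$ cells, each of length $\asymp\delta Y$. ``Many cells'' means $\ga1/\delta$ of these.
\item A \emph{lift} of $\beta$ of mesh $\delta$ is a function
$$g(n)=\E_p\,\epsilon_p(n)\,p1_{p\mid n}\,\beta(n/p),$$
where $|\epsilon_p|\le1$ and $\epsilon_p$ is constant on each cell. If $\beta$ is bounded and at scale $Y$, then $g$ is bounded and at scale $YR$.
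\item A function $g$ is \emph{$k$-structured} at mesh $\delta$ if, for many cells $I$, there are a progression $P\subseteq I$ and a $k$-dual function $F_I$ with $|\sum_PgF_I|\ga|I|$. For a lift, the mesh is that of the lift unless another is named.
\item A function $\beta$ is \emph{pretentious} if there are $q\la1$, $a\in\Z$ and $|T|\le X^{O(1)}$ with
$$\int_T^{T+1/\delta}\Big|\sum_{n\equiv a\ (q)}\beta(n)n^{-1-it}\Big|^2dt\ga1.$$
This is unaffected if $\delta$ is multiplied by $X^{o(1)}$.
\end{itemize}

\begin{theorem}\label{lifting}
For each $k\ge1$ there is $C_k$ with the following property. Let $\beta$ be bounded and at scale $Y\le X^{O(1)}$, with $\delta Y\ga R^{C_k}$. If $\beta$ has a $k$-structured lift of mesh $\delta$, then $\beta$ is pretentious.
\end{theorem}

This is proved in Section 8. We return to $\delta=X^{-\sigma}$.

\begin{proposition}\label{typeII}
Let $\beta$ be as at the start of this section. If $\cS(\beta)$ is large, then $\beta$ is pretentious.
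\end{proposition}
\begin{proof}
Apply Lemma \ref{sampling}(b) to each sum $\sum_vF(vb)\overline{F(vb')}$, with $w_p=p1_{p\mid v}-1$. It shows that $\cS(\beta)$ stays large when the weight $\nu(v)$ is inserted. Writing $v=pv'$, we find that for many $v'\asymp V/R$,
$$\E_p\Big|\sum_b\beta(b)F(v'pb)\Big|\ga\delta B.$$
The function $n\mapsto F(v'n)$ is $k$-dual, and its support meets $O(1)$ cells. Each cell arises from $O(\delta V/R)$ values of $v'$. So for many cells $I$ there is a $k$-dual $F_I$ with $\E_p|\sum_{pb\in I}\beta(b)F_I(pb)|\ga\delta B$. Choosing the $\epsilon_p$ on $I$ to align these sums gives a $k$-structured lift of $\beta$, and Theorem \ref{lifting} applies.
\end{proof}

\subsection{The Case of Short Factors}
\begin{proposition}
In case \textup{(II)}, if all $x_i\le\tau/2$, then \eqref{goal} is negligible.
\end{proposition}
\begin{proof}
We may choose $S$ with $1/2\le x_S\le1-\tau$. We may also arrange that $S$ contains a null factor. Indeed, if it does not, then its complement does, and all exponents in $S$ are below $3\eta$. In that case move indices from $S$ to the complement until the sum over the complement first reaches $1/2$, and use the resulting set instead.

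By Proposition \ref{typeII}, it suffices to show that $\beta$ is not pretentious. Split each factor into residue classes modulo $q$. We must then show that $\int\prod_{i\in S}|A_i(t)|^2dt$ is negligible, where the $A_i$ are the sums in Lemma \ref{null} and the range has length $X^\sigma$.

Because of the null factor, the range $|t|\le X^c$ contributes negligibly for some $c>0$. On the remaining range every $A_i$ with $x_i>0$ is negligible. We discard the $t$ at which some $|A_i(t)|\le X^{-1}$, and pass to a set $\mathcal E$ on which $|A_i|\approx N_i^{-s_i}$ whenever $x_i>0$. Let $s=\min s_i>0$. On $\mathcal E$ the integrand is $\la X^{-2sx_S}\le X^{-s}$. Put $T_0=X^\tau$. Since $19\tau/8<1$, it is enough to prove that
\begin{equation}\label{density}
|\mathcal E|\la T_0^{19s/8}.
\end{equation}

This is trivial for $s\ge1/2$. Otherwise take a factor with $s_i=s$. Its length is $\la T_0^{1/2}$, so one of its powers has length $T_0^{m+o(1)}$ with $19/24\le m\le19/16$. We apply Lemma \ref{LV} to this power. The first term in each bound has exponent $2ms\le19s/8$. The other exponents of $T_0$ are bounded as follows.
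$$\begin{array}{llll}
m\ge\frac56,&s\le\frac14:&\text{by \eqref{hux},}&1-m(2-6s)\le5s-\frac23;\\[3pt]
m\ge\frac56,&s\ge\frac14:&\text{by \eqref{mvt},}&1-m(1-2s)\le\frac16+\frac53s;\\[3pt]
m\le\frac56,&s\le\frac13:&\text{by \eqref{gm},}&m(4s-\frac25)\le\max(0,\frac{10}3s-\frac13)\ \text{ and}\\[3pt]
&&&1-m(\frac85-4s)\le\frac{19}6s-\frac4{15};\\[3pt]
m\le\frac56,&s\ge\frac13:&\text{by \eqref{mvt},}&1-m(1-2s)\le\frac5{24}+\frac{19}{12}s.
\end{array}$$
Each right side is at most $19s/8$ in its range. This proves \eqref{density}.
\end{proof}

\section{Controlling the Type III Sum}
In case (III), let $\gamma=\alpha_i$ and $W=N_i$. Then $\gamma$ is null and $X^{1-2\tau}\la W\la X^{\tau/2}$. For $UVW\asymp X$, define the matrix
$$M_{U,V}(u,v)=\sum_w\gamma(w)F(uvw)\qquad(U<u\le2U,\quad V<v\le2V),$$
and put $\cM=H/\sqrt{UV}\asymp\delta W\sqrt{UV}$. If \eqref{goal} is large, then the operator norm satisfies $\|M_{U,V}\|\ga\cM$ for some $U,V\le X^\tau$. With indices taken modulo $l$, put
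\begin{equation}\label{trace}
\mathrm{Tr}_l(U,V):=\operatorname{tr}(M_{U,V}M_{U,V}^*)^l=\sum_{\mathbf w,\mathbf u,\mathbf v}\prod_{i=1}^l\gamma(w_i)\overline{\gamma(w_i')}F(u_iv_iw_i)\overline{F(u_{i+1}v_iw_i')}.
\end{equation}
Given $\mathbf w=(w_i,w_i')_{i\le l}\in(W,2W]^{2l}$, we call $(\mathbf u,\mathbf v)$ a \emph{cycle} if all the products $u_iv_iw_i$ and $u_{i+1}v_iw_i'$ lie in $(X,X+H]$.

\begin{lemma}\label{cycles}
Let $l\in\{3,4\}$ and $U,V\la X^{\tau+\kappa}$. For each $\mathbf w$, the cycles with $U<u_1\le4U$ can be covered by disjoint convex sets $\cB\subset\R^{2l}$, in such a way that
$$\sum_{\mathbf w}\sum_\cB\vol\cB\la\cM^{2l},\qquad\sum_{\mathbf w}\sum_\cB n(\cB)\vol\cB\la X^{-\kappa}\cM^{2l}.$$
\end{lemma}
\begin{proof}
Put $r_i=w_i/w_i'$. In a cycle $u_{i+1}=r_iu_i(1+O(\delta))$, so $r_1\cdots r_l=1+O(\delta)$. Call such $\mathbf w$ \emph{admissible}. Since $\delta W^3\ge1$, the divisor bound shows that $\la\delta W^{2l}$ tuples are admissible.

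Cut $(U,4U]$ into intervals $(y,y+\rho U]$. For admissible $\mathbf w$, put $u_i^0=yr_1\cdots r_{i-1}$ and $v_i^0=X/(w_iu_i^0)$. Let $\cB$ be the set of $(\mathbf u,\mathbf v)$ with
$$u_1=y(1+\xi)\in(y,y+\rho U],\qquad\Big|\frac{u_i}{u_i^0}-1-\xi\Big|\le C\delta,\qquad\Big|\frac{v_i}{v_i^0}-1+\xi\Big|\le C\delta$$
for all $i$. These sets cover the cycles, because $\xi^2\ll\delta$. Each has volume $\asymp\rho\delta^{2l-1}(UV)^l$, which gives the first bound.

Put $T_1=X^{\tau+2\kappa}=X^{8/19-\kappa}$. A narrow vector $(h,h')\in\Z^l\times\Z^l$ satisfies
\begin{equation}\label{narrow}
|h|\le T_1/U,\qquad|h'|\le T_1/V,\qquad h\cdot\mathbf u^0-h'\cdot\mathbf v^0\ll L_0/\rho.
\end{equation}
We fix $(h,h')$ and count the pairs $(\mathbf w,y)$ that satisfy \eqref{narrow}. Suppose first that $h\ne0$, and put $a(\mathbf w)=\sum_ih_ir_1\cdots r_{i-1}$. We claim that for $s\ge1/W$,
\begin{equation}\label{wcount}
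\#\{\mathbf w\text{ admissible}:|a(\mathbf w)|\le s|h|\}\la sW^{2l-2}(1+\delta W^2)\la s\,\frac{X^\tau}{W^2}\,\delta W^{2l}.
\end{equation}

We may assume that $s$ is below a small constant. Relabel cyclically so that $\gcd(w_i,w_i')$ is least for $i=l$. Since $r_1\cdots r_l=1+O(\delta)$ and $\delta\le s$, we still have $a(\mathbf w)\ll s|h|$. Restrict this least gcd to a range $[G,2G)$. Some partial sum $a_m=\sum_{i\le m}h_ir_1\cdots r_{i-1}$ with $m<l$ has size $\gg|h|$. Write $a=a_m+r_ma'$, where $a_m$ and $a'$ involve neither $r_m$ nor $r_l$. Then $|a'|\gg|h|$. We now choose the pairs $(w_i,w_i')$ in three stages.
\begin{itemize}
\item Each of the $l-2\ge1$ pairs with $i\ne m,l$ has gcd at least $G$, so it can be chosen in $O(W^2/G)$ ways.
\item The ratio $r_m$ is then confined to an interval of length $O(s)$. This leaves $O(sW^2)$ pairs.
\item The ratio $r_l$ is then confined to an interval of length $O(\delta)$. This interval contains $O(1+\delta W^2)$ reduced fractions with denominator at most $2W$, and each gives $O(G)$ pairs.
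\end{itemize}
Multiplying these counts and summing over dyadic $G$ proves \eqref{wcount}.

For fixed $\mathbf w$, the last condition in \eqref{narrow} has the form $ay-b/y\ll L_0/\rho$, with $b$ independent of $y$. It holds for a proportion $O(\rho+L_0/(\rho U|a|))$ of the values of $y$. We sum \eqref{wcount} dyadically in $s$. The number of pairs $(\mathbf w,y)$ satisfying \eqref{narrow}, divided by $\delta W^{2l}/\rho$, is then
\begin{equation}\label{prop}
\la\frac{X^\tau}{W^2}\Big(\rho+\frac1W+\frac{L_0}{\rho U|h|}\Big).
\end{equation}
If $h=0$, we apply \eqref{wcount} to $h'$ and the ratios $v^0_{i+1}/v^0_i=w_i'/w_{i+1}$. This gives \eqref{prop} with $V|h'|$ in place of $U|h|$.

There are $O((T_1^2W/X)^l)$ vectors $(h,h')$, and $T_1^2W/X\ge1$. The average of $1/(U|h|)$ over $0<|h|\le T_1/U$ is $O(1/T_1)$, and likewise for $h'$. Both $\rho$ and $L_0/(\rho T_1)$ are $\la X^\kappa/W$. So the sum of \eqref{prop} over $(h,h')$ is
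$$\la\Big(\frac{T_1^2W}X\Big)^4\frac{T_1}{W^3}=\frac{T_1^9W}{X^4}\la\frac{T_1^{19/2}}{X^4}\le X^{-\kappa}.$$
This gives the second bound.
\end{proof}

\begin{lemma}\label{bilinear}
Let $UW\ga X^{1-\tau-\kappa}$. Put
$$A(t)=\sum_{U<u\le2U}a(u)u^{-1-it},\qquad\Gamma(t)=\sum_{W<w\le2W}a'(w)w^{-1-it},$$
where $\sum|a(u)|^2\la U$ and $a'$ is bounded. Let $\mathcal E$ lie in an interval of length $O(X^\sigma)$, and suppose $\Gamma$ is negligible on $\mathcal E$. Then $\int_{\mathcal E}|A\Gamma|^2$ is negligible.
\end{lemma}
\begin{proof}
Write $U\approx X^u$ and $W\approx X^w$. If the claim fails, there is a set of measure $\ga X^{2y+2z}$ on which $|A|\approx X^{-y}$ and $|\Gamma|\approx X^{-z}$, with $z>0$. Apply \eqref{mvt} and \eqref{hux} to $A$, and \eqref{mvt} to $\Gamma^2$. As $z>0$ and $2w\le\tau$, we obtain
$$2z\le\sigma-u,\qquad2z\le\sigma-2u+4y,\qquad2y\le2z+\tau-2w.$$
Adding the first two inequalities to twice the third gives $3u+4w\le2\sigma+2\tau$. But $3u+4w\ge3(1-\tau-\kappa)>4\tau$.
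\end{proof}

\begin{proposition}
In case \textup{(III)}, the quantity \eqref{goal} is negligible.
\end{proposition}
\begin{proof}
Suppose it is large. Then $\mathrm{Tr}_4(U,V)\ga\cM^8$ for some $U,V\le X^\tau$.

\emph{Step 1: moving a prime.} Let $\Sigma_p$ be the part of the sum \eqref{trace} for $\mathrm{Tr}_4(U,V)$ in which $p$ divides every $u_i$. The map $(\mathbf u,\mathbf v)\mapsto(\mathbf u/p,p\mathbf v)$ shows that $\Sigma_p$ is also the part of the sum for $\mathrm{Tr}_4(U/p,Vp)$ in which $p$ divides every $v_i$. We claim that
\begin{equation}\label{move}
\cM^{-8}\,\E_p|\mathrm{Tr}_4(U,V)-p^4\Sigma_p|\quad\text{and}\quad\cM^{-8}\,\E_p|\mathrm{Tr}_4(U/p,Vp)-p^4\Sigma_p|
\end{equation}
are negligible.

For the second quantity, take the sets $\cB$ given by Lemma \ref{cycles} for $(U/R,VR)$, together with their tilings. None of these depends on $p$. Apply Lemma \ref{tiling} to the intersection $\Omega$ of $\cB$ with the ranges $U/p<u_i\le2U/p$ and $Vp<v_i\le2Vp$. The points not covered by tiles inside $\Omega$ contribute $\la R^4(X^{-\kappa}+L/L_0)$, which is negligible. On each tile inside $\cB$, apply Lemma \ref{sampling}(b) with $w_p=p^41_{p\mid v_1,\dots,v_4}-1$. These tiles have $\la\cM^8$ points in all, so they contribute $\la R^{-c}$. The first quantity in \eqref{move} is treated in the same way.

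Hence $\mathrm{Tr}_4(U/p,Vp)\ga\cM^8$ for some $p$. The product $UV$, and so $\cM$, is unchanged. After $O(1/\eta)$ such moves, we may assume that $X^\tau\la V\la X^{\tau+\kappa}$.

\emph{Step 2: returning to a bilinear form.} Lemmas \ref{cycles} and \ref{tiling} with $l=3$ give $\mathrm{Tr}_3(U,V)\la\cM^6$. Since $\mathrm{Tr}_4\le\|M_{U,V}\|^2\,\mathrm{Tr}_3$, we get $\|M_{U,V}\|\ga\cM$. So there is a function $\alpha$ on $(U,2U]$ with $\sum|\alpha|^2\le U$ for which $\cS(\alpha*\gamma)$ is large. By dyadic pigeonholing, we may assume that $|\alpha|\asymp z$ on its support, for some $z>0$.

We show that $z\la1$. Let $A$ and $\Gamma$ be as in Lemma \ref{bilinear}, with $a=|\alpha|$ and $a'=1$. Bound $F$ and $\gamma$ trivially, and majorize the condition $b/b'=1+O(\delta)$ by a Fej\'er kernel. This gives
$$1\la\cS(\alpha*\gamma)\la\int_{|t|\le1/\delta}|A(t)\Gamma(t)|^2dt.$$
For each fixed $c>0$, the range $|t|\ge X^c$ contributes negligibly, by \eqref{qrh} and Lemma \ref{bilinear}. Therefore $A(0)$ is large. But $A(0)\ll1/z$, so $\alpha$ is bounded.

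\emph{Step 3: conclusion.} Proposition \ref{typeII} now shows that $\alpha*\gamma$ is pretentious. Split $\alpha$ and $\gamma$ into residue classes modulo $q$. As $\gamma$ is null, Lemmas \ref{null} and \ref{bilinear} give a contradiction.
\end{proof}

This proves Theorem \ref{dualform}, subject to Theorem \ref{lifting}.

\section{Reduction to the Pretentious Case}
We now prove Theorem \ref{lifting}. Throughout, $\delta=X^{-s+o(1)}$ with $s>0$ fixed, $\beta$ is bounded and at scale $Y$, and $\delta Y\ga R^{C_k}$.

For $k\ge2$ and a lift $g$, define the \emph{local dual} $G$ of $g$ to be $\overline{D_k(g1_I)}$ on each cell $I$. It is bounded, and on each cell it agrees with a $k$-dual function. By \eqref{unfold}, there are $(k-1)$-dual functions $\Psi_{I,h}$ with
\begin{equation}\label{G}
G(x)=|I|^{-1}\sum_{|h|<|I|}(g1_I)(x+h)\Psi_{I,h}(x)\qquad(x\in I).
\end{equation}

\begin{lemma}[Gluing]\label{glue}
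Let $k\ge2$, and let $g$ be a $k$-structured lift of $\beta$ of mesh $\delta$. Then its local dual $G$ has a $k$-structured lift of some mesh $\approx\delta$.
\end{lemma}
\begin{proof}
By Lemma \ref{dual}, $g$ has large $U^k$ norm on many cells, so $\sum g\overline G\ga YR$. By the definition of a lift,
$$\E_p\sum_I\Big|\sum_{pb\in I}\beta(b)\overline{G(pb)}\Big|\ga Y.$$
We may replace the partition $\{I/p\}$ by any partition into intervals of length $O(\delta_1Y)$, at a cost $\la Y\delta_1/\delta$. So we may use the cells $J$ of a suitable mesh $\delta_1\approx\delta$, which do not depend on $p$. Cauchy--Schwarz then gives
$$\E_{p,p'}\sum_J\Big|\sum_{b\in J}G(pb)\overline{G(p'b)}\Big|\ga Y.$$
Refine once more, to the partition $\{I/(pp')\}$, where $I$ now runs over the cells of a smaller mesh $\delta_2\approx\delta$. For many of these cells $I$, which lie at scale $YR^2$, we obtain
\begin{equation}\label{agree}
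\E_{p,p'}1_{p\ne p'}\Big|\sum_{pp'b\in I}G(pb)\overline{G(p'b)}\Big|\ga|I|/R^2.
\end{equation}

Fix such a cell and put $v_{p'}(n)=p'1_{p'\mid n}G(n/p')1_I(n)$. The inner sum in \eqref{agree} equals $p'^{-1}\sum_nv_{p'}(pn)\overline{G(n)}$. So there are $|\epsilon_{p,p'}|\le1$, with $\epsilon_{p,p}=0$, such that the functions $v^{(p)}=\E_{p'}\epsilon_{p,p'}v_{p'}$ satisfy
$$\E_p\Big|\sum_nv^{(p)}(pn)\overline{G(n)}\Big|\ga|I|/R.$$
The interval $I/p$ meets at most two of the original cells, so $G$ agrees there with a $k$-dual function. Lemma \ref{dual}(b) gives
\begin{equation}\label{sparse}
\E_p\,p^{k+1}\sum_{(x,h)\in p\Z^{k+1}}\Delta_hv^{(p)}(x)\ga|I|^{k+1}.
\end{equation}

We now remove the restriction to $p\Z^{k+1}$. For $\mathbf p=(p_\omega)\in\cP^{\{0,1\}^k}$, put $\Phi_{\mathbf p}(x,h)=\prod_\omega\cC^{|\omega|}v_{p_\omega}(x+\omega\cdot h)$ and $q=\prod_\omega p_\omega$. Replacing $p^{k+1}1_{p\Z^{k+1}}$ by $1$ changes the left side of \eqref{sparse} by at most
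\begin{equation}\label{change}
\E_{\mathbf p}\E_p1_{p\nmid q}\Big|\sum_{x,h}\big(p^{k+1}1_{(x,h)\in p\Z^{k+1}}-1\big)\Phi_{\mathbf p}(x,h)\Big|.
\end{equation}
The coefficients $\epsilon_{p,p'}$ no longer appear.

Split $(x,h)$ into cosets $z+q\Z^{k+1}$. The function $\Phi_{\mathbf p}$ vanishes on a coset unless $p_\omega\mid x+\omega\cdot h$ there for every $\omega$. On the remaining cosets, $t\mapsto q^{-1}\Phi_{\mathbf p}(z+qt)$ is a product of $k$-dual functions of integer affine forms, supported in a cube of side $O(|I|/q)$. By Lemma \ref{sampling}(b), the quantity \eqref{change} is
$$\la R^{-c}\sum_{1\le x,h_1,\dots,h_k\le|I|}\ \prod_\omega\nu(x+\omega\cdot h)\la R^{-c}|I|^{k+1}.$$
Thus $\|v^{(p)}\|_{U^k(I)}$ is large for some $p$. Choose one such $v^{(p)}$ on each of our cells, and take zero on the other cells. This defines a lift of $G$, which is $k$-structured by Lemma \ref{dual}(c).
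\end{proof}

\begin{lemma}[Degree lowering at a high scale]\label{lower}
Let $k\ge2$. There is $s'=s'(k,s,\eta)>s$ with the following property. If $Y\ge X^{s'+1}$ and $g$ is a $k$-structured lift of $\beta$ of mesh $\delta$, then $g$ is $(k-1)$-structured at a mesh $\delta'\approx X^{-s'}$ with $\delta/\delta'\in\Z$.
\end{lemma}
\begin{proof}
Fix $J$ with $J\eta\ge s+\eta$. Put $A=R^J$, $m=k-2$ and $K=2^m$.

\emph{Step 1: many multipliers.} Put $g_0=g$. By Lemma \ref{glue}, there are $k$-structured lifts $g_1,\dots,g_J$, all of mesh $\approx\delta$, where $g_j$ is a lift of the local dual $G_{j-1}$ of $g_{j-1}$. Choose a cell $I^*$ on which $g_J$ has large $U^k$ norm. Put $g^*=g_J1_{I^*}$ and $N=|I^*|$.

We claim the following for $j=J,J-1,\dots,0$. For many tuples $(p_{j+1},\dots,p_J)\in\cP^{J-j}$, with product $a$, we have
\begin{equation}\label{chain}
\Big|\sum_{b\in I'}g_j(b)\Psi(b)D_kg^*(ab+y)\Big|\ga N/a.
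\end{equation}
Here $y\in\Z$, $\Psi$ is $(k-1)$-dual, and $I'$ is a subinterval of a cell $I$ for $g_j$. All of these may depend on $a$, and $\log(aI)$ lies within distance $\la\delta$ of $\log I^*$.

For $j=J$ this is Lemma \ref{dual}(c). Given \eqref{chain}, insert the definition of the lift $g_j$. For many $p$ we obtain the same kind of bound for $G_{j-1}(b)\Psi(pb)D_kg^*(apb+y)$ on $I'/p$. Restrict to one cell, insert \eqref{G}, fix a good $h$, and translate $b$. This gives \eqref{chain} for $j-1$, and proves the claim.

For $j=0$ we obtain $\ga A$ integers $a\asymp A$. Those belonging to a given cell lie in an interval of length $U\approx\delta A\ga R$. Hence many cells $I$ receive $\ga U$ values of $a$. Fix such a cell, put $V=|I|\approx N/A$, and write $g$ for $g1_I$.

\emph{Step 2: frequencies.} In \eqref{chain}, expand $D_kg^*$ as a sum over increments $z_1,\dots,z_k$. For $t\in[V]^m$, replace $b$ by $b+t_1+\dots+t_m$ and $z_i$ by $z_i-at_i$ $(i\le m)$, and average over $t$. A factor of $D_kg^*$ with $\omega_i=1$ for some $i\le m$ is then independent of $t_i$.

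As $\Psi$ is $(m+1)$-dual, we may replace $\Psi(t_1+\dots+t_m+b)$ by a product of $m$ functions, each independent of one $t_i$, and one function of $t$ alone. Apply \eqref{box} in $t$, and then fix $t^0$ and $t^1$ and take absolute values. This removes the function of $t$ alone. With $h=t^1-t^0$, we find that for many $h\in[-V,V]^m$,
$$\Big|\sum_b\Delta_h(g1_{I'})(b)\,D_2(\Delta_{ah}g^*)(ab+y)\Big|\ga V.$$
Write $\hat u(\xi)=\sum u(n)e(-\xi n)$, so that $D_2u(x)=N^{-2}\int_0^1|\hat u(\xi)|^2\overline{\hat u(\xi)}e(-\xi x)d\xi$. By Parseval, there is $\psi=\psi(a,h)$ with
\begin{equation}\label{freq}
|\widehat{\Delta_{ah}g^*}(\psi)|\ga N,\qquad|\widehat{\Delta_h(g1_{I'})}(a\psi)|\ga V.
\end{equation}

For many $h$, this holds for $\ga U$ values of $a$. Fix such an $h$. The function $\Delta_h(g1_{I'})$ is the restriction of $\Delta_hg$ to an interval. Rounding the endpoints of that interval and using the large sieve, we see that the numbers $a\psi(a)$ lie in $\la1$ arcs of length $1/V$. So there are $\theta=\theta(h)$ and a set $\mathcal A$ of $\ga U$ values of $a$ such that
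\begin{equation}\label{theta}
\|a\psi(a)-\theta\|\le1/V\qquad(a\in\mathcal A).
\end{equation}
We may take $\theta$ to be one of the numbers $a\psi(a)$.

\emph{Step 3: $\theta$ is close to a rational.} By \eqref{freq}, there are unimodular $\epsilon(a)$ with
$$\sum_{a\in\mathcal A}\sum_x\epsilon(a)e(-\psi(a)x)\prod_{\omega\in\{0,1\}^m}\cC^{|\omega|}g^*(x+a\,\omega\cdot h)\ga UN.$$
The factor indexed by $\omega$ is invariant under $(a,x)\mapsto(a+1,x-\omega\cdot h)$. Average over $U$ steps in each of these $K$ directions, apply \eqref{box}, and sum the resulting geometric series in $x$. For many $(a,u)\in\Z\times\Z^K$ in a box with sides $\asymp U$, all the numbers $a_\iota=a+\iota\cdot u$, $\iota\in\{0,1\}^K$, then lie in $\mathcal A$ and satisfy
$$\Big\|\sum_\iota(-1)^{|\iota|}\psi(a_\iota)\Big\|\la1/N.$$
Multiply by $\prod_\iota a_\iota$ and use \eqref{theta}. For these $(a,u)$ we get
\begin{equation}\label{poly}
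\|\theta\,\Pi(a,u)\|\la A^{2^K}/V,\qquad\text{where }\ \Pi(a,u):=\Big(\prod_\iota a_\iota\Big)\sum_\iota\frac{(-1)^{|\iota|}}{a_\iota}.
\end{equation}
Here $\Pi$ is a fixed integer polynomial. It is nonzero, because the sum has a pole along $a=0$.

Suppose a set has density $\lambda\ga1$ in our box. Among $O(1/\lambda)$ consecutive translates of it in a coordinate direction, two meet in a set of density $\gg\lambda^2$. So \eqref{poly} still holds for many $(a,u)$ after $\Pi$ is differenced in any chosen coordinate with a suitable positive step $\la1$. Difference according to the exponents of a monomial of top degree. This turns $\Pi$ into a nonzero constant, so there is a positive integer $q\la1$ with $\|q\theta\|\la A^{2^K}/V$.

\emph{Step 4: shorter intervals.} By pigeonholing, the same $q$ serves for many $I$ and many $h$. Put $V'=\lfloor V/A^{2^K+1}\rfloor$. For $l\in[V']$ the quantity $e(\theta ql)-1$ is negligible. So the second bound in \eqref{freq} gives
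$$\sum_{b\in\Z}\sum_{h\in\Z^m}\E_{l,l'\in[V']}\Delta_hg(b+ql)\overline{\Delta_hg(b+ql')}\ga V^{m+1}.$$
Replace $b$ by $b+q(t_1+\dots+t_m)$ and $h_i$ by $h_i-qt_i$, and average over $t\in[V']^m$. One factor becomes $g(b+q(t_1+\dots+t_m+l))$. Every other factor is independent of one of $t_1,\dots,t_m,l$.

Let $P=b+q[(k-1)V']$. By \eqref{box2}, or trivially if $k=2$, for many $b$ the function $g1_P$ has large $U^{k-1}$ norm on the convex hull of $P$. By Lemma \ref{dual}(c), $g$ correlates on $P$ with a $(k-1)$-dual function.

Take $\delta'=\delta/\lceil A^{2^K+1}\rceil$. Each $P$ meets $\la1$ cells of mesh $\delta'$, and each such cell meets $\la V'$ of the progressions $P$. So $g$ is $(k-1)$-structured at mesh $\delta'$. The lemma follows with $s'=s+(2^K+1)J\eta$.
\end{proof}

The next lemma recovers the original mesh, however much the cells have been shortened.

\begin{lemma}\label{mellin}
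Let $g$ be a lift of $\beta$ of mesh $\delta$. Suppose $g$ is $1$-structured at a mesh $\delta'$, with $\delta/\delta'\in\Z$ and $\delta'Y\ga R$. Then $\beta$ is pretentious with respect to $\delta$.
\end{lemma}
\begin{proof}
The progressions on which $g$ has a large sum have common difference $\la1$. We may assume that they all have the same difference $q$ and lie in the same class modulo $q$. The restriction of $g$ to this class is a sum of lifts of the functions $\beta1_{n\equiv a\,(q)}$. Replacing $\beta$ by one of these functions, we may assume that the progressions are intervals.

Choose $\delta''\approx\delta'$ with $\delta''/\delta'$ sufficiently small, and put
$$b(u)=\frac1{\delta''}\sum_{u<\log n\le u+\delta''}\frac{\beta(n)}n\qquad(u\in\R).$$
This function is bounded, is supported in an interval of length $O(1)$, and has total variation $\la1/\delta''$. With $\hat b(\xi)=\int b(u)e^{-i\xi u}du$, we have
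\begin{equation}\label{bhat}
|\hat b(\xi)|\le\min\Big(1,\frac2{\delta''|\xi|}\Big)\Big|\sum_n\beta(n)n^{-1-i\xi}\Big|.
\end{equation}

The hypothesis gives $\int|\E_p\epsilon_p(e^u)b(u-\log p)|\,du\ga1$. Put $w_{p,p'}(u)=b(u-\log p)\overline{b(u-\log p')}$. The $\epsilon_p$ are constant on cells of mesh $\delta$, so Cauchy--Schwarz gives
$$\E_{p,p'}\sum_j\Big|\int_{j\delta}^{(j+1)\delta}w_{p,p'}(u)\,du\Big|\ga1.$$
Hence $\E_{p,p'}\int|\E_{r\in[0,\delta_1]}w_{p,p'}(u+r)|^2du\ga1$ for a suitable $\delta_1\approx\delta$. Now let $r$ be the difference of two independent uniform points of $[0,\delta_1]$, and put $K_r(u)=b(u+r)\overline{b(u)}$. Expanding the square and using Plancherel,
$$\E_r\int|\hat K_r(t)|^2\,|\E_pp^{-it}|^2dt\ga1.$$

We have $\int|\hat K_r|^2\la1$ and $\hat K_r(t)\la1/(\delta''|t|)$. By \eqref{qrh}, $\E_pp^{-it}\la(1+|t|)^{-1}+R^{-1/8}$ for $|t|\le X^{O(1)}$. So $\E_r|\hat K_r(t)|^2$ is large for some $t$. Put $m(\xi)=|\hat b(\xi+t)\hat b(\xi)|$. Since $2\pi\hat K_r(t)=\int\hat b(\xi+t)\overline{\hat b(\xi)}e^{ir(\xi+t)}d\xi$, we obtain
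$$\iint m(\xi)m(\xi')\min\big(1,(\delta_1|\xi-\xi'|)^{-2}\big)\,d\xi\,d\xi'\ga1.$$
As $\int m\la1$, the function $m$ has large integral over some interval of length $1/\delta_1$. By Cauchy--Schwarz, so does $|\hat b|^2$. By \eqref{bhat}, this interval lies at height $X^{O(1)}$, and $\beta$ is pretentious.
\end{proof}

\begin{lemma}[Descent]\label{descent}
Let $k\ge2$, and let $g$ be a lift of $\beta$ of mesh $\delta$ whose local dual $G$ is pretentious. Then $g(n)n^{-iT}$ is $(k-1)$-structured at mesh $\delta$ for some $|T|\le X^{O(1)}$.
\end{lemma}
\begin{proof}
By \eqref{gallagher}, there is $T$ such that many cells $I$ contain a progression $P$ with $|\sum_PG(n)n^{-iT}|\ga|I|$. Fix such a cell, with least element $n_0$. By Taylor's theorem, $n^{-iT}=e(\phi(n))$ on $I$ up to a negligible error, where $\phi(n_0+x)=\sum_ja_jx^j$ has bounded degree.

By Lemma \ref{dual}(b), $e(\phi)$ has large $U^k(I)$ norm. The sum defining this norm runs over a convex polytope. Cutting it into small boxes, we find a box on which the sum is $\ga|I|^{k+1}$. In the $k$-fold difference of $\phi$, the monomial $x^{j-k}h_1\cdots h_k$ has coefficient $\pm a_j\,j!/(j-k)!$. So Lemma \ref{weyl} gives $q\la1$ with $\|qa_j\|\la|I|^{-j}$ for all $j\ge k$.

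Let $\phi_0$ be the part of $\phi$ with $j<k$. For any $\lambda\ga1$, we can split $I$ into $\la1$ progressions on each of which $e(\phi-\phi_0)$ varies by at most $\lambda$. Hence $|\sum_{P'}G\,e(\phi_0)|\ga|I|$ for some progression $P'\subseteq I$. By \eqref{G}, for some $h$,
$$\Big|\sum_{n\in P'}(g1_I)(n+h)\Psi_{I,h}(n)e(\phi_0(n))\Big|\ga|I|.$$
The function $e(\phi_0(n)-\phi_0(n+h))$ lies in $\cD_{k-1}$. Therefore $g\,e(\phi_0)$ correlates with a $(k-1)$-dual function on $(P'+h)\cap I$. Splitting into progressions once more, we may replace $e(\phi_0(n))$ by $n^{-iT}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
We use induction on $k$, with $C_k$ increasing in $k$. The case $k=1$ is Lemma \ref{mellin}. Let $k\ge2$, let $g$ be a $k$-structured lift of $\beta$, and write $Y=X^{y+o(1)}$.

Suppose first that $y$ exceeds a sufficiently large constant $y_0(k,s,\eta)$. A lift of mesh $\delta$ is also a lift of mesh $\delta/j$ for every positive integer $j$. So we can apply Lemma \ref{lower} $k-1$ times, and then apply Lemma \ref{mellin}. This shows that $\beta$ is pretentious.

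For smaller $y$ we use downward induction in steps of $\eta$. This takes boundedly many steps. The local dual $G$ of $g$ is at scale $X^{y+\eta+o(1)}$, and it has a $k$-structured lift by Lemma \ref{glue}. Hence $G$ is pretentious. By Lemma \ref{descent}, $g(n)n^{-iT}$ is $(k-1)$-structured for some $|T|\le X^{O(1)}$. This function is a lift of $\beta(n)n^{-iT}$. By the induction on $k$, $\beta(n)n^{-iT}$ is pretentious, and therefore so is $\beta$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Applications}
The following strengthens the theorem on linear equations in primes in \cite{MPPTW}, where the side length is $X^{3/5+\varepsilon}$ and the error term is $o(H^d)$. In this section $H$ is a free parameter.

\begin{theorem}\label{linear}
Let $\psi_1,\dots,\psi_t$ be integer affine forms on $\Z^d$. Suppose their linear parts $\dot\psi_i$ are nonzero and pairwise non-proportional, with coefficients of size at most $B$. Let $X^{11/19+\varepsilon}\le H\le X$. Let $\Omega$ be a convex subset of a cube of side $H$, on which $0<\psi_i\le X$ for all $i$. Then, for some $c=c(d,t,B,\varepsilon)>0$,
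$$\sum_{n\in\Omega\cap\Z^d}\prod_{i=1}^t\Lambda(\psi_i(n))=\vol(\Omega)\prod_p\beta_p+O(H^dX^{-c}),\qquad\sum_{n\in\Omega\cap\Z^d}\prod_{i=1}^t\mu(\psi_i(n))\ll H^dX^{-c}.$$
Here the product is over all primes, and $\beta_p=\E_{n\in(\Z/p\Z)^d}\prod_i\frac p{p-1}1_{p\nmid\psi_i(n)}$.
\end{theorem}
\begin{proof}
Let $Q$ be a small power of $X$. The function $\Lambda_{\le Q}$ is bounded on $[X]$, since $|c_q(n)|=\varphi((q,n))$ for squarefree $q$. We first show that $H^{-d}\sum_{n\in\Omega}\prod_if_i(\psi_i(n))$ is negligible if all the $f_i$ are bounded and one of them, say $f_1$, is $\mu$ or $\Lambda-\Lambda_{\le Q}$.

Choose $v_0,\dots,v_t\in\Z^d$ of size $O(1)$ such that $\dot\psi_1(v_j)$ equals the same positive integer $m$ for all $j$, and $\dot\psi_j(v_j)=0$ for $j\ge2$. Put $H'=\lfloor HX^{-\varepsilon/2}\rfloor$, and average over the shifts $n\mapsto n+\sum_js_jv_j$ with $s_j\in[H']$. The points within $O(H')$ of the boundary of $\Omega$ contribute negligibly.

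For $j\ge2$, the $j$th factor is independent of $s_j$. By \eqref{box2}, the average over $s$ is therefore controlled by the $U^{t+1}$ norm of $f_1$, restricted to a residue class modulo $m$, on an interval of length $\asymp H'$. The restriction does not increase the norm, since the indicator of a residue class is an average of linear phases. So Theorem \ref{main} applies.

This proves the estimate for $\mu$, and it allows us to replace each $\Lambda$ by $\Lambda_{\le Q}$. Counting lattice points in residue classes gives
$$\sum_{n\in\Omega}\prod_i\Lambda_{\le Q}(\psi_i(n))=\vol(\Omega)\sum_{q_1,\dots,q_t\le Q}\prod_i\frac{\mu(q_i)}{\varphi(q_i)}\ \E_n\prod_ic_{q_i}(\psi_i(n))+O(Q^{O(1)}H^{d-1}).$$
By Lemma \ref{ramanujan}, completing the sum over the $q_i$ changes it by $O(Q^{-1/(8t)})$. The completed sum is $\prod_p\beta_p$, because $1-c_p(n)/(p-1)=\frac p{p-1}1_{p\nmid n}$.
\end{proof}

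In particular, for each $t$, the weighted count of $t$-term progressions of primes in $(X,X+X^{11/19+\varepsilon}]$ satisfies the Hardy--Littlewood asymptotic with a power saving.

\appendix
\section{Dirichlet Polynomials and Exponential Sums}

\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]
No Dirichlet $L$-function has a zero with $\Re s>7/8$.
\end{theorem}

We use this through the standard consequences of a zero-free half-plane. Fix $\epsilon>0$, and let $\chi$ be a character modulo $q$. Littlewood's argument, by the Borel--Carath\'eodory and three circles theorems, bounds $L$, $1/L$ and $L'/L$ by $O_\epsilon((q(2+|\Im s|))^\epsilon)$ when $\Re s\ge7/8+\epsilon$ and $|s-1|\ge\epsilon$; compare \cite[Chapter 13]{MV}. Perron's formula then gives, for $q\la1$, every $a$, $1\le y\le X^{O(1)}$ and $|t|\le X^{O(1)}$,
\begin{equation}\label{qrh}
\sum_{\substack{n\le y\\n\equiv a\,(q)}}\mu(n)n^{-it}\la y^{7/8},\qquad\sum_{\substack{n\le y\\n\equiv a\,(q)}}f(n)n^{-it}\la\frac y{1+|t|}+y^{7/8}\quad(f=1,\Lambda).
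\end{equation}
In the same way, for $1\le q,y\le X$,
\begin{equation}\label{qrh2}
\sum_{\substack{m\le y\\(m,q)=1}}\frac{\mu(m)}m\la y^{-1/8},\qquad\frac q{\varphi(q)}+\sum_{\substack{m\le y\\(m,q)=1}}\frac{\mu(m)\log m}m\la y^{-1/8}.
\end{equation}

\begin{lemma}[Large values]\label{LV}
Let $1\le N,T\le X^{O(1)}$, and let $A(t)=\sum_{n\asymp N}a(n)n^{-1-it}$ with $\sum|a(n)|^2\la N$. Let $\mathcal E$ be the set of $t$ in an interval of length $T$ at which $|A(t)|\ge1/Z$. Then
\begin{align}
|\mathcal E|&\la Z^2+TN^{-1}Z^2,\label{mvt}\\
|\mathcal E|&\la Z^2+TN^{-2}Z^6.\label{hux}
\end{align}
If $a$ is bounded, then also
\begin{equation}\label{gm}
|\mathcal E|\la Z^2+N^{-2/5}Z^4+TN^{-8/5}Z^4.
\end{equation}
\end{lemma}

These are the mean value theorem, Huxley's estimate \cite[Corollary 9.9]{IK}, and \cite[Theorem 1.1]{GM}. The position of the interval does not matter, since the coefficients may be twisted by $n^{-it_0}$.

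Gallagher's lemma \cite{Ga} states that
\begin{equation}\label{gallagher}
\int_{|t|\le1/\delta}\Big|\sum_na(n)n^{-it}\Big|^2dt\ll\delta^{-2}\int_0^\infty\Big|\sum_{x<n\le e^\delta x}a(n)\Big|^2\frac{dx}x.
\end{equation}

Finally, we use Weyl's inequality in several variables; see \cite[Proposition B.1]{L1}.

\begin{lemma}\label{weyl}
Let $\phi=\sum_{\mathbf j}a_{\mathbf j}x^{\mathbf j}$ be a real polynomial of bounded degree in $d$ variables, and let $N\ge X^c$. Suppose $|\sum_{x\in\cB}e(\phi(x))|\ga N^d$ for a box $\cB\subseteq[-N,N]^d$. Then there is a positive integer $q\la1$ such that $\|qa_{\mathbf j}\|\la N^{-|\mathbf j|}$ for all $\mathbf j\ne0$.
\end{lemma}

\end{document}
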